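\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\real}{\operatorname{Re}}
\newcommand{\imag}{\operatorname{Im}}

\title{On the splitting of the collision orbits in the St{\o}rmer problem:\\ Exponential asymptotics and chaos at all small energies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a charged particle trapped in the field of a magnetic dipole (the St{\o}rmer problem) at small speed $\epsilon$. On each energy level, one orbit leaves the dipole to the south and one falls into it from the north. We prove that they miss each other at the equator by an angle asymptotic to $C\epsilon^{-1/8}\exp(-3\sqrt3/(16\epsilon))$. The constant $C$ is the limit of an explicit increasing sequence of positive numbers, so no nondegeneracy assumption is needed. We deduce that every sufficiently low energy level contains a horseshoe and carries no nonconstant real-analytic first integral, and that the topological entropy stays bounded away from zero as $\epsilon\to0$. This proves, for all small energies, the insolubility that Dragt and Finn (1976) inferred from numerical experiments. The proof adapts the approach of Christensen and Kristiansen (2026) to the slow passage through a Hopf bifurcation: we continue the two orbits along elliptic paths to a complex zero of the field strength, blow up this point, and carry their difference back by a linear equation.
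\end{abstract}

\section{Introduction}
The subject of this paper is the system
\begin{equation}\label{stormer}
 \frac{d^2}{dt^2}(\rho,z)=-\psi\nabla\psi,\qquad
 \psi=\frac1\rho-\frac{\rho}{r^3},\qquad r=\sqrt{\rho^2+z^2},\quad \rho>0,
\end{equation}
on the energy levels
\begin{equation}\label{energy}
 \rho_t^2+z_t^2+\psi^2=\epsilon^2,\qquad 0<\epsilon\ll1.
\end{equation}
It describes a charged particle in the field of a dipole at the origin, after reduction by the axial symmetry and a scaling. Here $(\rho,z)$ are cylindrical coordinates, $\psi$ is the azimuthal velocity and $\epsilon$ is the speed. For $\epsilon<1/4$ the level \eqref{energy} has a bounded component $M_\epsilon$. A particle in $M_\epsilon$ gyrates about the field line $\psi=0$ and bounces between the hemispheres. This is the basic model of the Van Allen belts.

The problem goes back to St{\o}rmer's work on the aurora, see \cite{St} and the survey \cite{B81a}. Braun \cite{B70} obtained invariant tori at small energies. Dragt and Finn \cite{DF} found homoclinic points numerically and concluded that the problem is insoluble. For small $\epsilon$, however, the magnetic moment is an adiabatic invariant to all orders, and the effects that break it are exponentially small. We know of no earlier proof that the motion is chaotic in this regime. We give one here, based on an asymptotic formula for the relevant exponentially small quantity.

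\subsection{Problem description}
At a transverse crossing of the equator $z=0$, put
\[
 \zeta=\epsilon^{-1}(\psi+i\rho_t),\qquad |\zeta|<1.
\]
This number determines the state in $M_\epsilon$ up to the symmetry $z\mapsto-z$. Let $T(\zeta)$ be its value at the next crossing, whenever that crossing exists and is transverse. The map $T$ is injective and is a local analytic diffeomorphism.

By a \emph{collision orbit} we mean an orbit in $M_\epsilon$ that reaches the dipole from $z>0$ in finite forward time. Such orbits were computed by St{\o}rmer, and their existence is classical \cite{Ma,B70}. We construct them again because we need estimates that are uniform in $\epsilon$. For small $\epsilon$ there is exactly one, and we denote its last equator crossing by $\zeta_+$. Its image under $(z,t)\mapsto(-z,-t)$ leaves the dipole into $z<0$ and first meets the equator at $\overline{\zeta_+}$.

These two orbits follow the field line without gyrating, so they are one-dimensional, normally elliptic slow manifolds in $M_\epsilon$. The central question is whether they coincide, that is, whether $\imag\zeta_+=0$. Its relevance was recognized in \cite{DF}; see also \cite{B81a,B81b,IKY}. The map $T$ sends small circles about $\zeta_+$ approximately to circles about $\overline{\zeta_+}$, with a very strong twist. If the two centres differ, this produces chaos.

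\subsection{Main results}
Define rational numbers $v_n$ by $v_0=1$ and
\begin{equation}\label{rec}
 v_{n+1}=\sum_{j=0}^n\Big(2n^2+\frac54n+\frac7{16}-5j(n-j)\Big)v_jv_{n-j},
\end{equation}
and set
\[
 \Lambda_n=\frac{v_n}{\Gamma(2n+\frac18)},\qquad \kappa=\frac{3\sqrt3}{16}.
\]

\begin{theorem}\label{thm:split}
The sequence $(\Lambda_n)_{n\ge1}$ increases to a limit $\Lambda\in(0,\infty)$. For all sufficiently small $\epsilon>0$, the set $M_\epsilon$ contains exactly one collision orbit. This orbit crosses the equator, and its last crossing satisfies $\real\zeta_+=3\epsilon+O(\epsilon^2)$ and
\begin{equation}\label{formula}
 \imag\zeta_+=-\frac{2\pi\Lambda}{3^{19/16}}\,\epsilon^{-1/8}e^{-\kappa/\epsilon}\,(1+o(1)),\qquad \epsilon\to0.
\end{equation}
\end{theorem}

\begin{remark}\label{rem:num}
The first terms are $\Lambda_1,\dots,\Lambda_5\approx0.413,\ 0.459,\ 0.482,\ 0.496,\ 0.504$. Extrapolation suggests $\Lambda\approx0.536$. None of these values is used in the proofs.
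\end{remark}

The next result describes the twist. Its error terms are relative ones, which allows us to use it at exponentially small distances from $\zeta_+$. Let
\[
 \ell_*=\int_{-1}^1\sqrt{1+3x^2}\,dx=2+\frac{\log(2+\sqrt3)}{\sqrt3}
\]
be the length of the field line $\psi=0$.

\begin{proposition}\label{prop:twist}
There are $\epsilon_0,q_*,C_*>0$ such that, for $0<\epsilon<\epsilon_0$, the map $T$ is defined on $0<|\zeta-\zeta_+|<q_*$ and
\begin{equation}\label{twist}
 T(\zeta)=\overline{\zeta_+}+(\zeta-\zeta_+)\,e^{-i\Phi(\zeta)}\,(1+O(\epsilon))
\end{equation}
uniformly on this set. The function $\Phi$ is real and continuous, and
\[
 \Phi(\zeta)=C_*\,\epsilon^{-1}|\zeta-\zeta_+|^{-4/3}(1+o(1)).
\]
The time between the two crossings is $\epsilon^{-1}(\ell_*+o(1))$. Both $o(1)$ terms refer to the joint limit $(\epsilon,|\zeta-\zeta_+|)\to(0,0)$.
\end{proposition}

By a \emph{horseshoe} we mean a compact, transitive, locally maximal hyperbolic Cantor set. It contains infinitely many hyperbolic periodic points, and they have transverse homoclinic points.

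\begin{theorem}\label{thm:chaos}
For every sufficiently small $\epsilon>0$, the map $T$ has a horseshoe in $0<|\zeta-\zeta_+|\le4|\imag\zeta_+|$ with topological entropy at least $\sqrt3/(4\epsilon)$.
\end{theorem}

\begin{corollary}\label{cor}
For every sufficiently small $\epsilon>0$ the following holds.
\begin{enumerate}
\item[(a)] Every real-analytic first integral $M_\epsilon\to\R$ is constant.
\item[(b)] The flow of \eqref{stormer} has a compact invariant set in $M_\epsilon$ with topological entropy at least $\sqrt3/(4\ell_*)-o(1)$. In particular, this entropy exceeds $0.15$.
\end{enumerate}
\end{corollary}

The proof of Theorem~\ref{thm:split} follows the plan that Christensen and Kristiansen \cite{CK} used for attracting and repelling slow manifolds near a Hopf bifurcation. We extend the two orbits to complex latitudes along Neishtadt's elliptic paths \cite{N87}, on which the linearized fast motion is purely oscillatory. These paths lead to a point where the gyrofrequency vanishes. After a blowup of that point, the two orbits converge to solutions of a problem without parameters, and their distance is of order one. A linear equation along a curve transverse to the elliptic paths relates this distance to the splitting at the equator.

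\subsection{Discussion}
In \cite{CK} the leading problem in the blowup is linear, and it is solved by a Laplace integral. Our limit problem is nonlinear, and we have no explicit solution. The main new step is to reduce it to the scalar equation \eqref{Peq}, whose formal solution obeys the recursion \eqref{rec}. All weights in this recursion are positive, and this forces $\Lambda>0$. A further difference is that our slow manifolds are selected at the dipole, where the vector field is singular. The estimates must therefore be uniform up to that point.

Inner equations at complex singularities go back to Lazutkin \cite{La} and to Kruskal and Segur \cite{KS}. It is also standard to relate a Stokes constant to the late terms of a formal series; see \cite{BGLP} for a recent instance.

Three groups of earlier results are close to ours. First, Almeida, Moreira and Yoshida \cite{AMY} obtained nonintegrability of the St{\o}rmer problem by Ziglin's method. That method concerns integrals in the complex phase space, and it does not produce real chaotic orbits on a given energy level. Second, the general theory of adiabatic invariants gives exponentially small upper bounds \cite{N84,Su}, but not the lower bound needed here. Third, the plasma physics literature contains formal first-order calculations of the jump of the magnetic moment \cite{CRF,Bi}, in which the power $\epsilon^{-1/8}$ and the exponential factor already appear. In our setting such a calculation gives \eqref{formula} with $1/(2\Gamma(9/8))\approx0.531$ in place of $\Lambda$. It omits terms of the same order as those it keeps, although Remark~\ref{rem:num} suggests that the resulting error is only about one percent.

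We do not give an explicit threshold for $\epsilon$, and we make no claim about the remaining trapped energies. We also do not show that the chaotic orbits fill a set of positive measure.

\subsection{Outline}
Section~\ref{sec:basic} puts the problem in slow-fast form and locates the complex singularities. Section~\ref{sec:blowup} derives the limit problem and its formal solution. In Section~\ref{sec:cont} we construct the collision orbit and continue it into the blowup. Section~\ref{sec:diff} proves \eqref{formula}. Section~\ref{sec:twist} proves Proposition~\ref{prop:twist} and the uniqueness of the collision orbit, and Section~\ref{sec:chaos} proves Theorem~\ref{thm:chaos} and Corollary~\ref{cor}. Throughout, $C$ and the constants in $O(\cdot)$ and $\asymp$ are independent of $\epsilon$.

\section{Basic properties}\label{sec:basic}
Let $\lambda$ be the latitude, so that $(\rho,z)=r(\cos\lambda,\sin\lambda)$. Put
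\[
 x=\sin\lambda,\qquad c=\sqrt{1-x^2},\qquad D=\sqrt{1+3x^2}.
\]
The unit tangent and the unit normal of the field lines are
\[
 \mathbf b=(-2x\,\mathbf e_r+c\,\mathbf e_\lambda)/D,\qquad
 \mathbf n=(c\,\mathbf e_r+2x\,\mathbf e_\lambda)/D.
\]
Define $(\xi,\eta,u)$ by $\psi=\epsilon\xi$ and $(\rho_t,z_t)=\epsilon(u\mathbf b+\eta\mathbf n)$. Then \eqref{energy} reads $\xi^2+\eta^2+u^2=1$. We use the following functions of $x$:
\begin{equation}\label{coef}
 B=\frac D{c^6},\qquad k=\frac{2x}c,\qquad a=\frac{3(1+x^2)}{cD^3},\qquad
 h=\frac{3x}{c^2D},\qquad g=\frac{1-3x^2}{c^3D}.
\end{equation}
On the line $\psi=0$, the field strength is $B$ and the curvature is $a$. Differentiation gives
\begin{equation}\label{L}
 L:=h+ka=\frac{3x(3+5x^2)}{c^2D^3}=\frac{B_x}{DB}.
\end{equation}

\begin{lemma}\label{lem:coord}
Let $0<\epsilon<1/4$. The variables $(x,\xi,\eta,u)$ identify $M_\epsilon$ with $(-1,1)\times S^2$, and
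\[
 r=c^2\nu,\qquad \nu=\frac2{1+\sqrt{1-4\epsilon c^3\xi}}.
\]
With respect to the time $\tau$ given by $d\tau=\epsilon\,dt/\nu$, the flow is
\begin{equation}\label{flow}
 \dot x=\frac pD,\qquad
 \dot\xi=\Omega\eta+hu\xi,\qquad
 \dot\eta=-\Omega\xi+apu,\qquad
 \dot u=-ap\eta-h\xi^2,
\end{equation}
where $p=u+k\eta$ and $\Omega=B/(\epsilon\nu^2)-g\xi$.
\end{lemma}

\begin{proof}
For fixed $x$, the function $\psi=(r-c^2)/(cr^2)$ increases from $-\infty$ to $1/(4c^3)$ on $0<r\le2c^2$, and then decreases to $0$. Hence $M_\epsilon$ is the part of the energy level where $r<2c^2$. Solving $\psi=\epsilon\xi$ there gives the formula for $r$.

Next, $\nabla\psi=Dr^{-3}\mathbf n-\psi\rho^{-1}\mathbf e_\rho$ and $\rho^{-1}\mathbf e_\rho=\nu^{-1}(g\mathbf n-h\mathbf b)$. Therefore $\epsilon^{-1}\nu\nabla\psi=\Omega\mathbf n+h\xi\mathbf b$. With $\mathbf v=u\mathbf b+\eta\mathbf n$ we obtain
\[
 \dot{\mathbf v}=-\xi(\Omega\mathbf n+h\xi\mathbf b),\qquad
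 \dot\xi=(\Omega\mathbf n+h\xi\mathbf b)\cdot\mathbf v,\qquad
 \dot\lambda=\frac p{cD}.
\]
The vector $\mathbf n$ makes the angle $\lambda+\arctan(2\tan\lambda)$ with $\mathbf e_\rho$. The $\lambda$-derivative of this angle is $3(1+x^2)/D^2$. Thus $\dot{\mathbf n}=ap\,\mathbf b$ and $\dot{\mathbf b}=-ap\,\mathbf n$, and \eqref{flow} follows.
\end{proof}

Reflection in the equator and time reversal act by
\begin{equation}\label{sym}
 (x,\xi,\eta,u,\tau)\mapsto(-x,\xi,\eta,-u,\tau),\qquad
 (x,\xi,\eta,u,\tau)\mapsto(x,\xi,-\eta,-u,-\tau).
\end{equation}

As independent variable we take
\[
 s=\frac{x}{(1-x^2)^2},\qquad \frac{ds}{dx}=\frac{D^2}{c^6}=DB,\qquad \dot s=Bp.
\]
The dipole corresponds to $s=\pm\infty$. The function $D^2$ vanishes at $x_*=i/\sqrt3$, where $s=i\kappa$ and $c=c_*:=2/\sqrt3$. Put
\[
 \Pi=\C\setminus\{i\sigma:\sigma\in\R,\ |\sigma|\ge\kappa\},\qquad d(s)=\min_\pm|s\pm i\kappa|.
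\]

\begin{lemma}\label{lem:x}
The inverse function $x:\R\to(-1,1)$ extends to a bounded, odd, holomorphic function on $\Pi$. On $\Pi$ we have $|c^4|\asymp(1+|s|)^{-1}$ and $|D^4|\asymp\min(1,d)$. As $s\to i\kappa$,
\begin{equation}\label{D4}
 x\to x_*,\qquad D^4=\frac{256}{9\sqrt3}\,(\kappa+is)\,(1+o(1)).
\end{equation}
\end{lemma}

\begin{proof}
The finite critical values of the rational map $x\mapsto s$ are $\pm i\kappa$, taken at $\pm x_*$, and $0$, taken at $\infty$. So the real inverse extends to the open right and left half-planes. The map also sends the open segment between $\pm x_*$ diffeomorphically onto the open segment between $\pm i\kappa$. The germ at $s=0$ therefore continues along the latter segment and joins the two extensions.

If $x(s_n)\to\infty$, then $s_n\to0$, which contradicts $x(0)=0$. Hence $x$ is bounded. The roots of $s(1-x^2)^2=x$ depend continuously on $s$. By connectedness, $x\to\pm x_*$ as $s\to\pm i\kappa$ in $\Pi$, and $x\to\pm1$ as $s\to\infty$ with $\pm\real s>0$. Near $x_*$ we have
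\[
 D^2\sim2\sqrt3\,i\,(x-x_*),\qquad s-i\kappa\sim\tfrac{27}{64}\sqrt3\,i\,(x-x_*)^2,
\]
which gives \eqref{D4}. Finally, $c^4=x/s$, and $c\to0$ forces $s\to\infty$, while $D\to0$ forces $d\to0$. This proves the two-sided bounds.
\end{proof}

We now write $(\xi,\eta)=c\,y$ with $y=(y_1,y_2)$, and let a prime denote $d/ds$. For $u>0$ and $y$ small, \eqref{flow} becomes
\begin{equation}\label{outer}
 \epsilon y'=Jy+N(s,y),\qquad N=\Big(\frac1p-1\Big)Jy+\epsilon G,\qquad
 J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\end{equation}
Here $u=\sqrt{1-c^2(y_1^2+y_2^2)}$, $p=u+2xy_2$, and
\begin{equation}\label{G}
 G=\frac1p\Big(\frac{\nu^{-2}-1}{\epsilon}-\frac{gc}{B}\,y_1\Big)Jy
 +\Big(\frac hB\,\frac up\,y_1,\ fu\Big)-\frac{c'}c\,y,\qquad f:=\frac a{cB}.
\end{equation}
The function $\nu$ is analytic in $\epsilon c^4y_1$, and $(\nu^{-2}-1)/\epsilon=O(c^4y_1)$. The other coefficients are
\begin{equation}\label{coef2}
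 \frac{gc}B=\frac{(1-3x^2)c^4}{D^2},\qquad \frac hB=\frac{3xc^4}{D^2},\qquad
 f=\frac{3(1+x^2)c^4}{D^4},\qquad \frac{c'}c=-\frac{xc^4}{D^2}.
\end{equation}
By Lemma~\ref{lem:x}, these four functions and $c^4$ are holomorphic and $O(1/d)$ on $\Pi$. Hence there is $r_0>0$ such that $N$ is holomorphic and $G=O(1/d)$ for $s\in\Pi$ and $y\in\C^2$, $|y|<2r_0$. Cauchy's estimate in $y$ gives a constant $C_0$ with
\begin{equation}\label{Nbound}
 |N(s,0)|\le C_0\frac\epsilon d,\qquad
 \|\partial_yN(s,y)\|\le C_0\Big(|y|+\frac\epsilon d\Big),\qquad |y|<r_0.
\end{equation}
Since $J$ has eigenvalues $\pm i$, the elliptic paths of \eqref{outer} are the horizontal lines.

\section{Asymptotic series and blowup}\label{sec:blowup}
\subsection{Blowup}
Put $s=i\kappa+\epsilon Z$. Then $x-x_*=O(\sqrt\epsilon)$ for bounded $Z$, so this is the scaling chart of a blowup of $(x,\epsilon)=(x_*,0)$ with weights $(1,2)$. These weights are those of \cite{CK}, but here the fast variables are not rescaled.

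By \eqref{D4} and \eqref{coef2}, $\epsilon f\to-i/(4c_*Z)$, and the other terms of $\epsilon G$ are $O(\sqrt\epsilon)$. Also $2x_*=ic_*$. Therefore
\begin{equation}\label{Nlim}
 N(i\kappa+\epsilon Z,y)\to\hat N(Z,y):=\Big(\frac1p-1\Big)Jy+\Big(0,-\frac{iu}{4c_*Z}\Big)
\end{equation}
locally uniformly for $Z\in\C\setminus i[0,\infty)$ and $|y|<r_0$. In $\hat N$ we have $u=\sqrt{1-c_*^2(y_1^2+y_2^2)}$ and $p=u+ic_*y_2$. In the variables $(\xi,\eta)=c_*y$, the limit system $dy/dZ=Jy+\hat N$ reads
\begin{equation}\label{inner}
 \frac{d\xi}{dZ}=\frac\eta p,\qquad \frac{d\eta}{dZ}=-\frac\xi p-\frac{iu}{4Z},\qquad
 p=u+i\eta,\qquad \xi^2+\eta^2+u^2=1.
\end{equation}

\subsection{The formal solution}
\begin{lemma}\label{lem:P}
Along a solution of \eqref{inner}, the function $P=p^2$ satisfies
\begin{equation}\label{Peq}
 1-P=PP_{ZZ}-\frac14P_Z^2-\frac{PP_Z}{4Z}+\frac{7P^2}{16Z^2}.
\end{equation}
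\end{lemma}

\begin{proof}
The constraint gives $u_Z=i\eta/(4Z)$. Hence $p_Z=p/(4Z)-i\xi/p$, that is,
\[
 2i\xi=\frac P{2Z}-P_Z.
\]
From $p(u-i\eta)=1-\xi^2$ we get $2i\eta=p-(1-\xi^2)/p$. The first equation of \eqref{inner} thus becomes $2iP\xi_Z=P-1+\xi^2$. Eliminating $\xi$ gives \eqref{Peq}.
\end{proof}

\begin{lemma}\label{lem:formal}
The only formal solution of \eqref{Peq} in powers of $Z^{-2}$ is $\sum_{n\ge0}(-1)^nv_nZ^{-2n}$. Moreover, $0<\Lambda_1<\Lambda_2<\cdots$.
\end{lemma}

\begin{proof}
Insert a series of this form with unknown coefficients. The constant term gives $v_0=1$, and the coefficient of $Z^{-2n-2}$ gives
\[
 v_{n+1}=\sum_{j+l=n}\Big(2j(2j+1)-jl+\frac j2+\frac7{16}\Big)v_jv_l.
\]
Symmetrizing in $j$ and $l$ yields \eqref{rec}. Since $5j(n-j)\le5n^2/4$, all weights in \eqref{rec} are positive, and so all $v_n$ are positive. For $n\ge1$ we keep only the terms $j=0$ and $j=n$:
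\[
 \frac{v_{n+1}}{v_n}\ge4n^2+\frac52n+\frac78>4n^2+\frac52n+\frac9{64}
 =\frac{\Gamma(2n+2+\frac18)}{\Gamma(2n+\frac18)}.\qedhere
\]
\end{proof}

\section{Analytic continuation of the slow manifolds}\label{sec:cont}
\subsection{Continuation along elliptic paths}
We treat two cases at the same time:
\begin{itemize}
\item[(O)] equation \eqref{outer} on $\mathcal D=\{\real s\ge0,\ |\imag s|<\kappa\}$;
\item[(I)] the limit system, where $(s,\epsilon,N,d)$ stands for $(Z,1,\hat N,|Z|)$, on $\mathcal D=\{\real Z\ge0,\ Z\ne0\}$.
\end{itemize}
In both cases, $N$ is holomorphic and satisfies \eqref{Nbound} on the discs of radius $d(s)/2$ about the points $s\in\mathcal D$. We use the same $C_0$ and $r_0$ for both. Moreover, for $s\in\mathcal D$ and $t\ge0$,
\begin{equation}\label{ray}
 s+t\in\mathcal D,\qquad d(s+t)^2\ge d(s)^2+t^2.
\end{equation}
Write $\omega=\epsilon/d$ and $\mathcal D_K=\{s\in\mathcal D:d(s)\ge K\epsilon\}$.

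\begin{proposition}\label{prop:cont}
There are $K$ and $C$, depending only on $C_0$ and $r_0$, such that in each case the equation has a holomorphic solution on $\mathcal D_K$ with
\begin{equation}\label{ybound}
 |y-JN(s,0)|\le C\omega^2,\qquad |\epsilon y'|\le C\omega^2.
\end{equation}
\end{proposition}

\begin{proof}
Define $y^{(0)}=0$ and $y^{(j+1)}=J\big(N(s,y^{(j)})-\epsilon\,dy^{(j)}/ds\big)$. Let $\mathcal U_j$ be the union of the discs of radius $2^{-j}d(s)$ about the points $s\in\mathcal D_K$. For $j\ge1$, we have $d\asymp d(s)$ and $\omega\le2/K$ on each such disc. By \eqref{Nbound}, Cauchy's estimate and induction,
\[
 |y^{(j)}-y^{(j-1)}|\le C_j\omega^j,\qquad |y^{(j)}|\le2C_0\omega\qquad\text{on }\mathcal U_j,
\]
provided that $K$ is large in terms of $j$. The constants $C_j$ do not depend on $K$.

Let $I_n=\int_0^\infty(1+t^2)^{-(n+1)/2}dt$. Since $I_n\to0$, we can fix $n\ge2$ with $C_0(3C_0+1)I_n\le\frac12$. The function $y=y^{(n)}+\tilde y$ is a solution if
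\begin{equation}\label{fix}
 \tilde y(s)=-\frac1\epsilon\int_0^\infty e^{-Jt/\epsilon}
 \Big[N(\cdot,y^{(n)}+\tilde y)-N(\cdot,y^{(n)})+J(y^{(n)}-y^{(n+1)})\Big](s+t)\,dt.
\end{equation}
We solve this among functions that are continuous on $\mathcal D_K$ and holomorphic inside, with the norm $\sup|\tilde y|/\omega^n$. The matrix $e^{-Jt/\epsilon}$ is unitary, and \eqref{ray} gives
\[
 \frac1\epsilon\int_0^\infty\omega(s+t)^{n+1}dt\le I_n\,\omega(s)^n.
\]
Take $K$ so large that $|\tilde y|\le C_0\omega$ on the ball of radius $2C_{n+1}I_n$, and that $3C_0\omega<r_0$. By \eqref{Nbound}, the bracket in \eqref{fix} is then Lipschitz in $\tilde y$ with constant $C_0(3C_0+1)\omega$. So the right side of \eqref{fix} maps this ball to itself and contracts by the factor $\frac12$.

The fixed point satisfies the first bound in \eqref{ybound}, because $y^{(1)}=JN(s,0)$. The second bound follows from $\epsilon y'=J(y-y^{(1)})+N(s,y)-N(s,0)$. Since $y$ solves an analytic differential equation, it is also holomorphic at the boundary points that belong to $\mathcal D_K$.
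\end{proof}

We denote the solution by $y^+$ in case (O) and by $\hat y$ in case (I). We have $N(\bar s,\bar y)=\overline{N(s,y)}$ and $\hat N(\bar Z,-\bar y)=-\overline{\hat N(Z,y)}$. Each step of the construction respects these symmetries, so
\begin{equation}\label{real}
 y^+(\bar s)=\overline{y^+(s)},\qquad \hat y(\bar Z)=-\overline{\hat y(Z)}.
\end{equation}
In case (O), $JN(s,0)=(\epsilon f,0)$.

For real $s\ge0$, write $cy^+=(\xi_+,\eta_+)$ and $u_+=(1-\xi_+^2-\eta_+^2)^{1/2}$, regarded as functions of $x\in[0,1)$. On this half-line $d\asymp c^{-4}$ and $ds/dx\asymp c^{-6}$. Thus \eqref{ybound} gives
\begin{equation}\label{realbounds}
 \xi_+=O(\epsilon c^5),\qquad \eta_+=O(\epsilon^2c^9),\qquad
 \frac{d\xi_+}{dx},\ \frac{d\eta_+}{dx}=O(\epsilon c^3).
\end{equation}
Along this orbit $p=1+O(\epsilon)$, so $x$ increases from $0$ to $1$ in finite time. It is therefore a collision orbit, and $\zeta_+=\xi_+(0)+i\eta_+(0)$. Since $f(0)=3$, we have $\real\zeta_+=3\epsilon+O(\epsilon^2)$.

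\subsection{The limit near the singularity}
\begin{lemma}\label{lem:limit}
For each $R\ge K$, we have $y^+(i\kappa-i\epsilon R)\to\hat y(-iR)$ as $\epsilon\to0$.
\end{lemma}

\begin{proof}
Consider the ray $Z=-iR+t$, $t\ge0$. If $\epsilon R\le\kappa$, then on this ray $s=i\kappa+\epsilon Z$ lies in $\mathcal D_K$ and $\omega=1/|Z|$. In the variable $Z$, the construction in case (O) is that of case (I), with $N(i\kappa+\epsilon Z,y)$ in place of $\hat N$.

By \eqref{Nlim}, the holomorphic functions $y^{(j)}$, $j\le n+1$, converge to their counterparts in case (I), locally uniformly near the ray. The integrands in \eqref{fix} are bounded by $C|Z|^{-n-1}$. By dominated convergence, each Picard iterate of \eqref{fix}, starting from $\tilde y=0$, converges pointwise on the ray to its counterpart. The iterates approach the fixed point at a geometric rate that is independent of $\epsilon$, and the claim follows.
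\end{proof}

\section{Computing the difference}\label{sec:diff}
The composition of the two symmetries \eqref{sym} turns $y^+$ into a second solution of \eqref{outer},
\[
 y^-(s)=\big(y_1^+(-s),-y_2^+(-s)\big).
\]
Both solutions are defined on the segment $s=i\sigma$, $0\le\sigma\le\kappa-K\epsilon$, where $d=\kappa-\sigma$. By \eqref{real}, their difference on this segment is
\begin{equation}\label{Delta}
 \Delta:=y^+-y^-=(2i\imag y_1^+,\ 2\real y_2^+),\qquad \Delta(0)=(0,\,2\imag\zeta_+).
\end{equation}
On the segment, $c^2$ and $D^2$ are positive. We take positive roots and put $\beta=\sqrt B/c$, so that $\beta(0)=1$.

\begin{proposition}\label{prop:diff}
After increasing $K$ if necessary, we have, uniformly for $0\le\sigma\le\kappa-K\epsilon$,
\[
 \Delta(i\sigma)=(\imag\zeta_+)\,\beta(i\sigma)\,e^{\sigma/\epsilon}
 \Big[(i,1)+O\Big(\frac\epsilon d+e^{-2\sigma/\epsilon}\Big)\Big].
\]
\end{proposition}

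\begin{proof}
The difference solves the linear equation
\[
 \epsilon\Delta'=\Big(J+\int_0^1\partial_yN(s,y^-+t\Delta)\,dt\Big)\Delta.
\]
Since $f$ is even, \eqref{ybound} gives $y^-+t\Delta=(\epsilon f,0)+O(\omega^2)$. From \eqref{outer} and \eqref{G},
\[
 \Big(\frac1p-1\Big)Jy=2x\,(-y_2^2,\ y_1y_2)+O(|y|^3),\qquad
 \partial_yG=\operatorname{diag}\Big(\frac hB,0\Big)-\frac{c'}cI+O\Big(\frac{|y|}d\Big).
\]
Using $2xf=ka/B$, we obtain
\[
 \Delta'=\Big(\frac J\epsilon+A+O\Big(\frac\epsilon{d^2}\Big)\Big)\Delta,\qquad
 A=\operatorname{diag}\Big(\frac hB,\frac{ka}B\Big)-\frac{c'}cI.
\]
By \eqref{L}, $B'/B=L/B$, and so $\operatorname{tr}A=2\beta'/\beta$. Hence
\[
 A=\frac{\beta'}\beta I+m\operatorname{diag}(1,-1),\qquad m=\frac{h-ka}{2B}.
\]
Here $m=O(1/d)$ on $\Pi$, and $m'=O(1/d^2)$ on the segment by Cauchy's estimate.

The matrix $E=-\frac12\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ satisfies $JE-EJ=-\operatorname{diag}(1,-1)$. For large $K$, the substitution $\Delta=\beta e^{\sigma/\epsilon}(I+\epsilon mE)V$ is invertible and gives
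\[
 \frac{dV}{d\sigma}=\Big(\frac{iJ-I}\epsilon+O\Big(\frac\epsilon{d^2}\Big)\Big)V.
\]
The matrix $iJ$ is Hermitian with eigenvalues $\pm1$. Therefore
\[
 e^{(iJ-I)\sigma/\epsilon}=\tfrac12(I+iJ)+\tfrac12e^{-2\sigma/\epsilon}(I-iJ)
\]
has norm one for $\sigma\ge0$. The integral of $\epsilon/d^2$ from $0$ to $\sigma$ is at most $\epsilon/d(i\sigma)\le1/K$. Variation of constants and Gronwall's inequality yield
\[
 V(\sigma)=\tfrac12(I+iJ)V(0)+O\Big(\frac\epsilon d+e^{-2\sigma/\epsilon}\Big)|V(0)|.
\]
Finally, $V(0)=(\imag\zeta_+)[(0,2)+O(\epsilon)]$, and $\frac12(I+iJ)$ maps $(0,2)$ to $(i,1)$.
\end{proof}

From now on, $P$ is the function of Lemma~\ref{lem:P} that belongs to $\hat y$. It is holomorphic for $\real Z\ge0$, $|Z|\ge K$. By \eqref{ybound} and \eqref{real}, $P=1+O(1/Z)$ and $P(\bar Z)=\overline{P(Z)}$.

\begin{lemma}\label{lem:late}
Suppose that $\imag P(-iR)=R^{1/8}e^{-R}(S+O(1/R))$ for $R\ge K$, with $S\in\R$. Then $\Lambda_n\to-2S/\pi$.
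\end{lemma}

\begin{proof}
Consider $F(W)=P(\sqrt W)-1$ on $|W|\ge K^2$, cut along the negative axis. It tends to zero at infinity. At $W=-R^2$, its upper boundary value minus its lower one equals $-2i\imag P(-iR)$. Cauchy's formula gives
\[
 F(W)=F_0(W)+\frac2\pi\int_K^\infty\frac{R\,\imag P(-iR)}{R^2+W}\,dR,
\]
where $F_0$ is the contribution of the circle $|W|=K^2$. The function $F_0$ is holomorphic outside this circle and vanishes at infinity, and its coefficient of $W^{-n}$ is $O(K^{2n})$.

We expand $(R^2+W)^{-1}$ in powers of $W^{-1}$. Since the integrand decays exponentially, this gives an asymptotic expansion $F\sim\sum_{n\ge1}(-1)^n\tilde v_nW^{-n}$ in $\real W>0$, with
\[
 \tilde v_n=-\frac2\pi\int_K^\infty R^{2n-1}\imag P(-iR)\,dR+O(K^{2n})
 =\Gamma\Big(2n+\frac18\Big)\Big(-\frac{2S}\pi+O\Big(\frac1n\Big)\Big).
\]
The expansion can be differentiated termwise in smaller sectors, so it defines a formal solution of \eqref{Peq}. By Lemma~\ref{lem:formal}, $\tilde v_n=v_n$.
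\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
The collision orbit was constructed in Section~\ref{sec:cont}. Its uniqueness is Lemma~\ref{lem:unique} below, whose proof does not use the present section. Put
\[
 S_\epsilon=\frac{3^{19/16}}4\,\epsilon^{1/8}e^{\kappa/\epsilon}\imag\zeta_+.
\]
Fix $R\ge K$ and take $\sigma=\kappa-\epsilon R$. By \eqref{D4},
\[
 c_*\beta(i\sigma)=c_*^{-3}\Big(\frac{256\,\epsilon R}{9\sqrt3}\Big)^{1/8}(1+o(1))
 =\frac{3^{19/16}}4(\epsilon R)^{1/8}(1+o(1)).
\]
Proposition~\ref{prop:diff} then gives
\begin{equation}\label{match}
 c_*\Delta(i\sigma)=S_\epsilon R^{1/8}e^{-R}\big[(i,1)+O(1/R)+o(1)\big].
\end{equation}
The constant in $O(1/R)$ is independent of $R$, and $o(1)$ refers to $\epsilon\to0$ with $R$ fixed.

By Lemma~\ref{lem:limit} and \eqref{Delta}, $\Delta(i\sigma)$ converges to $\hat\Delta(R):=\hat y-\hat y^-$. Here $\hat y$ is evaluated at $-iR$, and $\hat y^-=(\overline{\hat y_1},-\overline{\hat y_2})$. Using \eqref{match} for one large $R$, we see that $S_\epsilon$ is bounded. Let $S$ be any limit point of $S_\epsilon$ as $\epsilon\to0$. Then
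\[
 c_*\hat\Delta(R)=R^{1/8}e^{-R}\big[S\,(i,1)+O(1/R)\big]\qquad\text{for all }R\ge K.
\]
As a function of $y$, the quantity $p^2$ in the limit system equals $1+2ic_*y_2+O(|y|^2)$. Its values at $\hat y$ and $\hat y^-$ are $P(-iR)$ and $\overline{P(-iR)}$. Both points are $O(1/R)$, so
\[
 \imag P(-iR)=c_*\hat\Delta_2(R)+O(|\hat\Delta(R)|/R)=R^{1/8}e^{-R}(S+O(1/R)).
\]
By Lemma~\ref{lem:late}, $\Lambda_n$ converges to the finite limit $\Lambda=-2S/\pi$. By Lemma~\ref{lem:formal}, $\Lambda>0$. Every limit point of $S_\epsilon$ thus equals $-\pi\Lambda/2$, which is \eqref{formula}.
\end{proof}

\section{Proof of Proposition \ref{prop:twist}}\label{sec:twist}
In this section all variables in \eqref{flow} are real and $0\le x<1$. All estimates are uniform in $x$. We measure the gyration relative to the collision orbit. Put $\theta=\eta_+/u_+$ and
\[
 X=\xi-\xi_+(x),\qquad Y=\eta-\theta(x)u,\qquad w=X+iY=qe^{-i\phi},\quad q=|w|.
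\]
By \eqref{realbounds}, $\theta=O(\epsilon^2c^9)$ and $\theta_x=O(\epsilon c^3)$. On the sphere,
\begin{equation}\label{zeros}
 (1+\theta^2)(u^2-u_+^2)=-2\xi_+X-2\theta uY-q^2.
\end{equation}
So for fixed $x$, the function $w$ vanishes exactly at the two points $(\xi_+,\eta_+,u_+)$ and $(\xi_+,-\eta_+,-u_+)$. The distance from any point of the sphere to the nearer of them is $O(q)$. The set $\{w=0\}$ consists of the collision orbit and its time reversal, and is therefore invariant.

Let $\ell(x)=\int_x^1D\,dx$ be the distance to the dipole along the field line. Then $2\ell(0)=\ell_*$, $\ell\asymp c^2$ and $B\asymp\ell^{-3}$. As $x\to1$,
\begin{equation}\label{pole}
 B\sim2\ell^{-3},\qquad L\sim3/\ell.
\end{equation}

\begin{lemma}\label{lem:avg}
On $\{w\ne0\}$ there are functions
\[
 \tilde\mu=\log(q^2/B)+O(\epsilon),\qquad \tilde\ell=\ell\,(1+O(\epsilon)),\qquad \tilde u=u+O(\epsilon)
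\]
such that
\[
 \dot{\tilde\mu}=O(\epsilon),\qquad \dot{\tilde\ell}=-\tilde u+O(\epsilon),\qquad
 \dot{\tilde u}=-\tfrac12Lq^2+O(\epsilon).
\]
Moreover, $\dot\phi=\epsilon^{-1}B\,(1+O(\epsilon c^3))$ and $u^2+q^2=1+O(\epsilon)$.
\end{lemma}

\begin{proof}
By \eqref{coef}, we have $a,k,p=O(c^{-1})$ and $h,L,\dot u=O(c^{-2})$. Also $\Omega=\epsilon^{-1}B+O(c^{-3})$ and $\partial_\xi\Omega=O(c^{-3})$. On the sphere,
\[
 u^2+q^2=1+(X^2-\xi^2)+(Y^2-\eta^2),
\]
which proves the last claim. From \eqref{flow} we get
\begin{equation}\label{XY}
 \dot X=\Omega Y+huX+E_1,\qquad \dot Y=-\Omega X+kauY-aq^2+E_2,
\end{equation}
where
\begin{align*}
 E_1&=\Omega\theta u+hu\xi_+-\frac pD\frac{d\xi_+}{dx},\\
 E_2&=-\Omega\xi_++a\big(1+X^2-\xi^2+Y^2-\eta^2\big)+ka\theta u^2-\frac{pu}D\theta_x+\theta(ap\eta+h\xi^2).
\end{align*}
Fix $x$, and regard $E_1,E_2$ as functions of $(\xi,\eta,u)$ in the closed unit ball. By \eqref{realbounds}, the gradient of every term is $O(\epsilon)$. Since $\{w=0\}$ is invariant, $E_1$ and $E_2$ vanish at the two zeros of $w$ on the sphere. Hence $E_1,E_2=O(\epsilon q)$ on the sphere.

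It follows from \eqref{XY} that $\dot q=O(c^{-2})$ and $\dot\phi=\Omega+O(c^{-2})$. This gives the formula for $\dot\phi$. By \eqref{L}, $\dot B/B=Lp$. Inserting $X=q\cos\phi$ and $Y=-q\sin\phi$, we find
\begin{align*}
 \frac d{d\tau}\log\frac{q^2}B&=(h-ka)u\cos2\phi+(2a+kL)q\sin\phi+O(\epsilon),\\
 \dot\ell&=-u+kq\sin\phi+O(\epsilon),\\
 \dot u&=-\tfrac12Lq^2-\tfrac12(h-ka)q^2\cos2\phi+auq\sin\phi+O(\epsilon).
\end{align*}
Each oscillating term is the real or imaginary part of $Fe^{in\phi}$, with $n\in\{1,2\}$. Here $F$ is the product of $c^{-j}$ with $j\le3$, a smooth function of $x\in[0,1]$, and a monomial in $(u,q)$. Since $\dot x=O(c^{-1})$ and $\dot u,\dot q=O(c^{-2})$, we have $F/B=O(c^{6-j})$ and $\frac d{d\tau}(F/B)=O(c^{3-j})$. Consequently,
\[
 \frac d{d\tau}\Big(\frac{\epsilon Fe^{in\phi}}{inB}\Big)=Fe^{in\phi}+O(\epsilon).
\]
Subtracting these primitives defines $\tilde\mu$, $\tilde\ell$ and $\tilde u$. For $\ell$ we have $j=1$, so the correction is $O(\epsilon c^5)=O(\epsilon\ell)$.
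\end{proof}

\begin{lemma}\label{lem:unique}
For small $\epsilon$, the collision orbit is unique.
\end{lemma}

\begin{proof}
Along a collision orbit, $B\to\infty$ in finite time while $q$ stays bounded. If $w\neq0$ on the final part of the orbit, this contradicts $\dot{\tilde\mu}=O(\epsilon)$. So $w=0$ there. Of the two orbits in $\{w=0\}$, only the one with $u=u_+$ approaches the dipole in forward time.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:twist}]
By symmetry we may start at $x=0$ with $u>0$. Let $q_0>0$ be the initial value of $q$. As long as $x\ge0$ and $\tau\le4$, Lemma~\ref{lem:avg} and $B(0)=1$ give
\begin{equation}\label{adiab}
 q^2=q_0^2B\,(1+O(\epsilon)).
\end{equation}
In particular, the orbit cannot reach the dipole during this time. Put $\ell_m=(2q_0^2)^{1/3}$ and fix a large number $R$. We divide the motion into three parts. In each, $o(1)$ refers to $(\epsilon,q_0)\to(0,0)$ with $R$ fixed.

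\emph{Approach.} While $\tilde\ell\ge R\ell_m$, we have $q^2=O(R^{-3})$ by \eqref{adiab}, and so $|u|=1+O(R^{-3}+\epsilon)$. Thus $u$ stays positive. The orbit cannot return to $x=0$, where $\dot x=u$. Hence $\tilde\ell$ decreases to $R\ell_m$ in time $\ell(0)+O(R^{-3})+o(1)$. This part contributes $O(R^{-2}\ell_m^{-2})$ to $\int B\,d\tau$.

\emph{Reflection.} Put $\chi=\tilde\ell/\ell_m$ and $\tau_1=\tau/\ell_m$. By \eqref{pole}, \eqref{adiab} and Lemma~\ref{lem:avg},
\[
 \frac{d\chi}{d\tau_1}=-\tilde u+o(1),\qquad \frac{d\tilde u}{d\tau_1}=-\frac32\chi^{-4}+o(1),
\]
uniformly for $\frac12\le\chi\le2R$. Initially $\chi=R$ and $\tilde u=(1-R^{-3})^{1/2}+o(1)$. The limiting solution satisfies $\tilde u^2+\chi^{-3}=1$. It turns at $\chi=1$ and crosses $\chi=R$ again, transversally, after a finite time. By continuous dependence, our orbit also returns to $\chi=R$, with $\tilde u=-(1-R^{-3})^{1/2}+o(1)$. This part takes $\tau$-time $o(1)$, and its contribution to $\int B\,d\tau$ is
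\[
 \ell_m^{-2}\Big(4\int_1^R\frac{\chi^{-3}\,d\chi}{\sqrt{1-\chi^{-3}}}+o(1)\Big).
\]

\emph{Return.} The estimates of the first part now apply with $u<0$. So $\tilde\ell$ increases until the orbit reaches $x=0$, which it crosses transversally.

Since $\ell_*<3$, the total time is less than $4$ when $R$ is large and $\epsilon,q_0$ are small. Hence \eqref{adiab} holds throughout. As $R$ can be taken arbitrarily large, the total $\tau$-time is $\ell_*+o(1)$, and
\[
 \Phi:=\int\dot\phi\,d\tau=C_*\epsilon^{-1}q_0^{-4/3}(1+o(1)),\qquad
 C_*=2^{4/3}\int_1^\infty\frac{\chi^{-3}\,d\chi}{\sqrt{1-\chi^{-3}}}.
\]
By transversality, $\Phi$ depends continuously on the initial point. The statement about the $t$-time follows from $\nu=1+O(\epsilon)$.

By \eqref{adiab}, the initial and final values of $w$ satisfy $w_{\rm out}=w_{\rm in}e^{-i\Phi}(1+O(\epsilon))$. On the equator $|u|=(1-|\zeta|^2)^{1/2}$, so
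\begin{align*}
 w_{\rm in}&=\zeta-\zeta_+-i\theta(u_{\rm in}-u_+)=(\zeta-\zeta_+)(1+O(\epsilon)),\\
 w_{\rm out}&=T(\zeta)-\overline{\zeta_+}-i\theta(u_{\rm out}+u_+)=(T(\zeta)-\overline{\zeta_+})(1+O(\epsilon)).
\end{align*}
This proves \eqref{twist} and the formula for $\Phi(\zeta)$.
\end{proof}

\section{Proofs of Theorem \ref{thm:chaos} and Corollary \ref{cor}}\label{sec:chaos}
We first construct symbolic dynamics by the standard argument of stretching along paths, compare \cite{KY}. We then apply the following theorem of Katok \cite{Ka}, in the form given in \cite[Theorem S.5.9]{KM}.

\begin{quote}
Let $\mu$ be an ergodic invariant probability measure, with entropy $h_\mu>0$, of a $C^2$ diffeomorphism of a compact surface. For every $\gamma>0$ there is a horseshoe in the $\gamma$-neighbourhood of the support of $\mu$ whose topological entropy exceeds $h_\mu-\gamma$.
\end{quote}

\begin{proof}[Proof of Theorem~\ref{thm:chaos}]
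By Theorem~\ref{thm:split}, the distance $\delta=|\zeta_+-\overline{\zeta_+}|$ is positive and $\delta\asymp\epsilon^{-1/8}e^{-\kappa/\epsilon}$. Put $r_1=|\zeta-\zeta_+|/\delta$ and $r_2=|\zeta-\overline{\zeta_+}|/\delta$, and let
\[
 Q=\{\zeta:\ \real\zeta\ge\real\zeta_+,\quad 1\le r_1\le1.2,\quad 0.9\le r_2\le1.3\}.
\]
In this range $|r_1-r_2|<1<r_1+r_2$. So $Q$ does not meet the line through the two centres, and $(r_1,r_2)$ maps $Q$ homeomorphically onto a rectangle. Call a path in $Q$ a \emph{crossing} if it joins the sides $r_1=1$ and $r_1=1.2$.

By \eqref{twist}, $T(Q)\subset\{0.9<r_2<1.3\}$ for small $\epsilon$. Also by \eqref{twist}, $T(\zeta)-\overline{\zeta_+}$ has a continuous argument $\Theta=-\Phi+O(1)$ on $Q$. Let $\Phi_0=C_*\epsilon^{-1}\delta^{-4/3}$. Then $\Theta/\Phi_0\to-1$ on the side $r_1=1$, and $\Theta/\Phi_0\to-1.2^{-4/3}>-0.8$ on the side $r_1=1.2$, uniformly as $\epsilon\to0$. Let $\mathcal J$ be the set of integers $j$ with $-0.95\,\Phi_0\le2\pi j\le-0.85\,\Phi_0$. Since $4\kappa/3=\sqrt3/4$,
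\begin{equation}\label{count}
 |\mathcal J|\asymp\epsilon^{-5/6}e^{\sqrt3/(4\epsilon)}.
\end{equation}
The sets
\[
 Q_j=\{\zeta\in Q:\ T(\zeta)\in Q,\ |\Theta(\zeta)-2\pi j|\le\pi/2\},\qquad j\in\mathcal J,
\]
are compact and pairwise disjoint.

Take a crossing and any $j\in\mathcal J$. On some subpath, $\Theta$ stays in $[2\pi j-\frac\pi2,2\pi j+\frac\pi2]$ and runs from one endpoint to the other. The image of this subpath lies in the half-annulus $\real\zeta\ge\real\zeta_+$, $0.9<r_2<1.3$. Its ends lie on the line through the centres, on opposite sides of $\overline{\zeta_+}$. At one end $r_1=|r_2-1|<0.3$, and at the other $r_1=r_2+1>1.9$. Hence a shorter subpath lies in $Q_j$ and is mapped onto a crossing.

By induction, every finite word in $\mathcal J$ is the itinerary of an orbit segment through the sets $Q_j$. By compactness, the same holds for every bi-infinite sequence. The points whose full orbits stay in $\bigcup_jQ_j$ thus form a compact invariant set, and the itinerary maps it continuously onto the full shift on $|\mathcal J|$ symbols. By the variational principle, this set carries an ergodic measure with entropy greater than $\log|\mathcal J|-1$.

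Choose a smoothly bounded closed disc $Q'\subset\{0<r_1\le2\}$ that contains $Q$ in its interior. The restriction $T|_{Q'}$ is a smooth embedding of a disc, so it extends to a $C^\infty$ diffeomorphism of the sphere. Katok's theorem gives a horseshoe of the extension in the interior of $Q'$, with entropy greater than $\log|\mathcal J|-2$. It is a horseshoe of $T$. By \eqref{count}, its entropy exceeds $\sqrt3/(4\epsilon)$ for small $\epsilon$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
(a) Restrict a real-analytic first integral to the disc $\{x=0,\ u>0\}$, where it is invariant under $T^2$. Take a periodic point of the horseshoe. By continuity, the integral has a constant value $I_0$ on its unstable manifold. There is a transverse homoclinic point, so by the inclination lemma infinitely many distinct arcs of this manifold converge in $C^1$ to the local unstable manifold.

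On each short line segment transverse to the local unstable manifold, the points where the integral equals $I_0$ therefore accumulate. By analyticity, it equals $I_0$ on all these segments. Using the flow, it equals $I_0$ on an open subset of $M_\epsilon$. Since $M_\epsilon$ is connected by Lemma~\ref{lem:coord}, the integral is constant.

(b) The orbits through the horseshoe, with both signs of $u$, form a compact invariant set. The flow on it is a suspension of a two-point extension of the horseshoe. By Proposition~\ref{prop:twist}, the roof function is $\epsilon^{-1}(\ell_*+o(1))$. By Abramov's formula and the variational principle, the entropy of the flow is at least
\[
 \frac{\sqrt3/(4\epsilon)}{\epsilon^{-1}(\ell_*+o(1))}=\frac{\sqrt3}{4\ell_*}+o(1).
\]
Finally, $\ell_*<2.8$ gives $\sqrt3/(4\ell_*)>0.154$.
\end{proof}

\end{document}
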